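\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,amsthm}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Leb}{\operatorname{vol}}
\newcommand{\RR}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\TT}{\mathbb T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}

\title{Exponential mixing for partially volume expanding diffeomorphisms and dominated splittings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a $C^{1+}$ diffeomorphism with a dominated splitting for which finite-time hyperbolicity fails only on sets of exponentially small volume. Neither bundle is assumed to be uniform. We prove that it has finitely many physical measures and that, up to a period, they are exponentially mixing and attract the volume exponentially fast. This applies to every partially volume expanding diffeomorphism. For those maps we also prove that the number of physical measures is upper semi-continuous in the $C^1$ topology, and we give an example of $u$-codimension $3$ whose center is not mostly contracting.
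\end{abstract}

\maketitle

\setcounter{tocdepth}{1} \tableofcontents

\section{Introduction}

The \emph{basin} $\cB(\mu)$ of an invariant probability $\mu$ of a map $f$ consists of the points $x$ for which $n^{-1}\sum_{j<n}\delta_{f^j(x)}$ converges weakly$^*$ to $\mu$. One calls $\mu$ \emph{physical} when its basin has positive volume. This paper is concerned with how fast physical measures mix and how they respond to perturbations.

Let $M$ be a compact Riemannian manifold, possibly with boundary. Let $f:M\to\operatorname{int}(M)$ be a $C^{1+}$ embedding, and put $\Lambda=\bigcap_nf^n(M)$. For closed $M$, this means that $f$ is a diffeomorphism and $\Lambda=M$. We assume that there is a \emph{dominated splitting} $T_\Lambda M=F\oplus E$: the two bundles are continuous, invariant, of constant positive dimension, and there are $C_0,c_0>0$ with
\begin{equation}\label{eq.dom}
\|Df^n|_{E_x}\|\,\|(Df^n|_{F_x})^{-1}\|\le C_0e^{-c_0n}\qquad(x\in\Lambda,\ n\ge1).
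\end{equation}
When $Df$ expands $F$ at every point, $f$ is \emph{partially hyperbolic} and we write $F=E^u$, $E=E^{cs}$. The dimension of $E^{cs}$ is the \emph{$u$-codimension}. A \emph{Gibbs $u$-state} is an invariant probability whose conditional measures on unstable leaves are absolutely continuous.

Finiteness of physical measures was proved by Bonatti, Viana~\cite{BV} for \emph{mostly contracting center}, which means that all Gibbs $u$-states have negative exponents along $E^{cs}$. Alves, Bonatti, Viana~\cite{ABV} treated mostly expanding centers, and Mi, Cao, Yang~\cite{MCY} a mixture of the two. Gan, Li, Viana, Yang~\cite{GLVY} call a partially hyperbolic map \emph{partially volume expanding} if $|\det Df|_H|>1$ for every hyperplane $H\supset E^u$. Their main theorem is that such a map has finitely many physical measures, with basins covering a set of full volume. It gives no rate of convergence or of mixing, and the behavior under perturbation is left open in~\cite{GLVY}.

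We prove exponential estimates under a much weaker hypothesis. Write $S_na=\sum_{j<n}a\circ f^j$. We say that the splitting has \emph{exponential tails} if, after adjusting $C_0$ and $c_0$, there are continuous functions $a,b:M\to\RR$ such that for all $n\ge1$
\begin{gather}
\|Df^n|_{E_x}\|\le C_0e^{S_na(x)},\qquad \|(Df^n|_{F_x})^{-1}\|\le C_0e^{S_nb(x)}\qquad(x\in\Lambda),\label{eq.ab}\\
\Leb\{S_na>-c_0n\}+\Leb\{S_nb>-c_0n\}\le C_0e^{-c_0n}.\label{eq.tail}
\end{gather}
The natural choices on a closed manifold are $a=\log\|Df|_E\|$ and $b=\log\|(Df|_F)^{-1}\|$. Condition \eqref{eq.tail} involves only the ambient volume, and nothing is asked of individual unstable disks.

\begin{main}\label{main.mixing}
Suppose that $f$ is $C^{1+}$ and has a dominated splitting with exponential tails. Then $f$ has finitely many physical measures and their basins cover a set of full volume. They are ergodic, with negative exponents along $E$ and positive exponents along $F$.

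Moreover, there is $k\ge1$ such that $f^k$ has finitely many physical measures $\nu_1,\dots,\nu_r$, with the following properties. For each $\alpha\in(0,1]$ there are $C>0$ and $\theta<1$ such that
\begin{gather}
\Big|\int\varphi'\,(\varphi\circ f^{kn})\,d\nu_j-\int\varphi'\,d\nu_j\int\varphi\,d\nu_j\Big|\le C\theta^n\|\varphi'\|_\alpha\|\varphi\|_\alpha,\label{eq.mixing}\\
\Big|\int\psi\,(\varphi\circ f^{kn})\,d\Leb-\sum_{j=1}^r\int_{\cB(\nu_j)}\psi\,d\Leb\int\varphi\,d\nu_j\Big|\le C\theta^n\|\psi\|_\alpha\|\varphi\|_\alpha\label{eq.conv}
\end{gather}
for all $n\ge0$ and all $\alpha$-H\"older functions $\varphi,\varphi',\psi$ with $\psi=0$ on $\partial M$. The physical measures of $f$ are the averages $k^{-1}\sum_{i<k}f^i_*\nu_j$.
\end{main}

The next result shows that Theorem~\ref{main.mixing} contains the main theorem of~\cite{GLVY} and its version for attracting sets. Let $\lambda^{\max}_E(x)$ be the largest Lyapunov exponent along $E$, and $\lambda^{\min}_F(x)$ the smallest one along $F$.

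\begin{main}\label{main.classes}
A $C^{1+}$ map $f$ has exponential tails in each of the following cases.
\begin{enumerate}
\item It is partially volume expanding, and $F=E^u$, $E=E^{cs}$.
\item The manifold is closed, and there is a dominated splitting $E^u\oplus E^{cu}\oplus E^{cs}$ with $E^u$ expanding and $E^{cu}$ possibly trivial. With $F=E^u\oplus E^{cu}$ and $E=E^{cs}$, every Gibbs $u$-state $\mu$, ergodic or not, such that $\int\log|\det Df|\,d\mu\le0$ satisfies
$\int\lambda^{\max}_E\,d\mu<0<\int\lambda^{\min}_F\,d\mu$.
\end{enumerate}
\end{main}

Exponential mixing has been proved for mostly contracting centers by Dolgopyat~\cite{Dol} and Castro~\cite{Cas}; see also~\cite{YS}. For uniformly contracting $E$ and non-uniformly expanding $F$ it is due to Alves, Li~\cite{AL} and Yang~\cite{Y2}. In all these works one bundle is uniform, and in the first group every Gibbs $u$-state of the attractor has to be contracting. Theorem~\ref{main.mixing} removes both restrictions. As far as we know, \eqref{eq.mixing} and \eqref{eq.conv} are new for partially volume expanding maps, and also for the mixed centers of~\cite{MCY}, which fall under case (2).

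The qualitative part of Theorem~\ref{main.mixing} is close to known results. In particular, Cao, Mi~\cite{CM} and Bai, Lin, Tian~\cite{BLT} recently obtained basin covering under hypotheses that involve no rate. Our theorem does not contain theirs, and they do not address the speed of mixing.

Our third result settles the perturbation problem raised in~\cite{GLVY}. Its model is the theory for mostly contracting centers in Dolgopyat, Viana, Yang~\cite{DVY}.

\begin{main}\label{main.stability}
Let $f$ be a $C^{1+}$ partially volume expanding diffeomorphism of a closed manifold, and let $f_n$ be $C^{1+}$ diffeomorphisms converging to $f$ in the $C^1$ topology.
\begin{enumerate}
\item If physical measures $\mu_n$ of $f_n$ converge to $\mu$, then $\mu$ is a convex combination of physical measures of $f$.
\item If $\mu_n\ne\mu_n'$ are physical measures of $f_n$ converging to $\mu$ and $\mu'$, then $\mu$ and $\mu'$ are mutually singular.
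\end{enumerate}
Hence the number of physical measures is $C^1$ upper semi-continuous, and the physical measures vary continuously wherever their number is constant.
\end{main}

In $u$-codimension at most $2$, partial volume expansion implies mostly contracting center~\cite[Theorem~B]{GLVY}. The authors of~\cite{GLVY} expected this to fail in $u$-codimension $3$, but had no example. We give one. It also shows that, for partially volume expanding maps, the results above are not special cases of the mostly contracting theory.

\begin{main}\label{main.example}
There is a $C^\infty$ partially volume expanding diffeomorphism of $\TT^2\times S^2$, of $u$-codimension $3$, having an ergodic Gibbs $u$-state with two positive center exponents.
\end{main}

To prove Theorem~\ref{main.mixing} we code orbits by a partition of unity. We cut each itinerary at the times where $F$ is expanded over the whole past and $E$ is contracted over the whole future. A piece between two consecutive cuts can be thickened along $E$, so its weight is bounded by ambient volume, to which \eqref{eq.tail} applies. Summing over the pieces gives a renewal equation with exponentially small coefficients.

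Several ingredients are borrowed. Cut times are simultaneous hyperbolic times in the sense of~\cite{ABV}, used like the regeneration times of Sznitman, Zerner~\cite{SZ}. Operator renewal equations come from Sarig~\cite{Sar} and Gou\"ezel~\cite{Gou}. Our norms are a variant of those of Gou\"ezel, Liverani~\cite{GL} and Demers, Liverani~\cite{DL}. The overlaps of the partition of unity are absorbed by a high iterate, as in Baladi, Tsujii~\cite{BT}.

\section{Preliminaries}\label{s.prelim}

Until the end of Section~\ref{s.A} we assume \eqref{eq.dom}--\eqref{eq.tail}. Fix $L\ge c_0$ with $\|Df^{\pm1}\|\le e^L$. Fix $\alpha>0$ such that $f$ is $C^{1+\alpha}$ and $\alpha L\le c_0/4$. It suffices to prove \eqref{eq.mixing} and \eqref{eq.conv} for this $\alpha$, because other exponents follow by approximation with Lipschitz functions. We write $\|\cdot\|_0$ for the supremum norm and $\|\cdot\|_\alpha=\|\cdot\|_0+[\,\cdot\,]_\alpha$. Put
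$$
g=f^N,\qquad \sigma=c_0N/4,\qquad \tau=2e^{-\sigma}.
$$
The integer $N$ will be large, and then a scale $\delta>0$ will be small. The letter $K$ denotes constants that depend on neither $N$ nor $\delta$, whereas $C$ may depend on both. Their values may change from line to line.

\subsection{Charts and graphs}

Let $u=\dim F$ and $d=\dim M$. Write $z=(x,y)\in\RR^u\times\RR^{d-u}$, $|z|=\max(|x|,|y|)$ and $\BB_r=\{|z|\le r\}$. For $p\in\Lambda$, let $\iota_p:\RR^d\to T_pM$ be linear and map the two factors isometrically onto $F_p$ and $E_p$.

Take a maximal $(\delta/K)$-separated set $\{p_i\}_{i\in I}$ in $\Lambda$, and the charts $\kappa_i(z)=\exp_{p_i}(\delta\iota_{p_i}z)$. No point lies in more than $K$ of the sets $\kappa_i(\BB_3)$. There are functions $\chi_i\ge0$, supported in $\kappa_i(\BB_1)$, such that $\chi_i\circ\kappa_i$ is $K$-Lipschitz and $\sum_i\chi_i\le1$, with equality near $\Lambda$. Put
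$$
a_i=\log\|Dg|_{E_{p_i}}\|,\qquad b_i=\log\|(Dg|_{F_{p_i}})^{-1}\|,\qquad J_i=|\det Dg|_{F_{p_i}}|.
$$
Then $|a_i|,|b_i|\le LN$. For $N$ large and $\delta$ small, \eqref{eq.dom} and \eqref{eq.ab} give
\begin{equation}\label{eq.aibi}
a_i+b_i\le-2\sigma,\qquad\text{and}\qquad a_i<S_Na+\sigma,\quad b_i<S_Nb+\sigma\quad\text{on }\kappa_i(\BB_3).
\end{equation}

Suppose that $g(\kappa_i\BB_1)$ meets $\kappa_j\BB_1$. As $\delta\to0$, the map $\kappa_j^{-1}g\kappa_i$ is uniformly $C^{1+\alpha}$ close on $\BB_4$ to an affine map with linear part $\operatorname{diag}(U,V)$, where
$$
\|U^{-1}\|=e^{b_i},\qquad \|V\|=e^{a_i},\qquad |\det U|=J_i.
$$
Cutting off the difference outside $\BB_3$, we obtain a diffeomorphism $G=G_{ij}=(G^x,G^y)$ of $\RR^d$. It equals $\kappa_j^{-1}g\kappa_i$ on $\BB_3$, and $\|DG-\operatorname{diag}(U,V)\|_\alpha$ is as small as we wish. For linear maps $P:\RR^u\to\RR^{d-u}$ with $\|P\|\le1$, set
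$$
\Theta(z,P)=(\partial_xG^y+\partial_yG^yP)(\partial_xG^x+\partial_yG^xP)^{-1},\qquad
\jmath(z,P)=\frac{J_i}{|\det(\partial_xG^x+\partial_yG^xP)|}.
$$
For the affine map these are $VPU^{-1}$ and $1$. So, for small $\delta$, we have $\|\Theta\|\le1$, $1/2\le\jmath\le2$, and
\begin{equation}\label{eq.slope}
\|\Theta(z,P)-\Theta(z',P')\|+|\jmath(z,P)-\jmath(z',P')|\le2e^{-2\sigma}\big(|z-z'|^\alpha+\|P-P'\|\big).
\end{equation}

Call a $C^1$ map $\gamma:\RR^u\to\RR^{d-u}$ \emph{admissible} if $\|D\gamma\|_0\le1$ and $[D\gamma]_\alpha\le1$. We identify $\gamma$ with its graph. Writing $\hat z=G(z)$, we have the following two properties.
\begin{itemize}
\item[(G1)] If $|\hat x-\hat x'|\le|\hat y-\hat y'|$, then $|x-x'|\le\frac12|y-y'|$ and $|\hat z-\hat z'|\le2e^{a_i}|z-z'|$.
\item[(G2)] The image of an admissible graph $\gamma$ is an admissible graph $\hat\gamma$, and $D\hat\gamma(\hat x)=\Theta(z,D\gamma(x))$. The induced map $\hat x\mapsto x$ is a $2e^{b_i}$-Lipschitz diffeomorphism with Jacobian $J_i^{-1}\jmath(z,D\gamma(x))$.
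\end{itemize}
Both follow by comparison with the affine map. For the H\"older constant in (G2), note that \eqref{eq.slope} gives $[D\hat\gamma]_\alpha\le4e^{-2\sigma}(2e^{LN})^\alpha\le8e^{-\sigma}\le1$.

\subsection{Cut times}

A \emph{word} of length $n\ge0$ is any sequence $\omega=(i_0,\dots,i_n)$ in $I$. Two words can be concatenated when the last letter of the first is the first letter of the second; that letter is then written once. Put
$$
P_j=\sum_{k<j}(b_{i_k}+\sigma),\qquad Q_j=\sum_{k<j}(a_{i_k}+\sigma),\qquad J_\omega=\prod_{k<n}J_{i_k}.
$$
We call $j\in[0,n]$ an \emph{$F$-time} if $P_j\le P_l$ for all $l\le j$. It is an \emph{$E$-time} if $Q_l\le Q_j$ for all $l\in[j,n]$, and a \emph{cut time} if it is both. Note that $0$ is always an $F$-time and $n$ is always an $E$-time. A word is
\begin{itemize}
\item \emph{hyperbolic} if $0$ and $n$ are cut times;
\item \emph{primitive} if it has no cut time in the open interval $(0,n)$;
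\item \emph{initial}, \emph{simple} or \emph{final} if its set of cut times is, respectively, $\{n\}$, $\{0,n\}$ with $n\ge1$, or $\{0\}$.
\end{itemize}
Words of the last three types are primitive.

\begin{lemma}\label{l.cut}
If $j$ is an $F$-time and $j'\ge j$ is an $E$-time, then $[j,j']$ contains a cut time. Every word is, in a unique way, the concatenation of an initial word, a possibly empty sequence of simple words, and a final word. The hyperbolic words of positive length are exactly the concatenations of simple words.
\end{lemma}

\begin{proof}
Replace $j$ by the last $F$-time in $[j,j']$. Then $P_l>P_j$ for $j<l\le j'$, because otherwise the first $l$ violating this would be an $F$-time. By \eqref{eq.aibi}, $Q_l-Q_j\le-(P_l-P_j)\le0$ for $j\le l\le j'$. As $j'$ is an $E$-time, so is $j$. This proves the first claim. In particular, every word has a cut time.

By the definitions, $t$ is a cut time of $\omega$ if and only if it is one for both $(i_0,\dots,i_t)$ and $(i_t,\dots,i_n)$. In that case the cut times of $\omega$ are those of the two pieces. So cutting at all cut times gives a decomposition as stated. Conversely, in any such concatenation the cut times are precisely the junctions.
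\end{proof}

\subsection{Volume of cylinders}

For $r\le3$, let $C^r_\omega$ be the set of points $p$ with $g^k(p)\in\kappa_{i_k}(\BB_r)$ for $0\le k\le n$. We regard it also as a subset of $\RR^d$, through $\kappa_{i_0}$. Let $m$ be Lebesgue measure on $\RR^d$, and let $m_\gamma(X)$ be the Lebesgue measure of $\{x:(x,\gamma(x))\in X\}$. Set $\eta=c_0/(8L)$ and $c_1=c_0\eta$.

\begin{lemma}\label{l.tail}
For every $i\in I$ and $n\ge0$, summing over words of length $n$,
$$
\sum_{\omega:\ i_0=i}m(C^3_\omega)\le K^{n+1},\qquad \sum_{\omega\text{ primitive}}m(C^3_\omega)\le CK^ne^{-c_1Nn}.
$$
\end{lemma}

\begin{proof}
A point lies in at most $K^{n+1}$ cylinders of length $n$. This gives the first bound. For the second we may assume $n\ge1/\eta$. Let $l=\lceil\eta n\rceil$, so that $1\le l\le2\eta n<n$. Take a primitive $\omega$ and $p\in C^3_\omega$.

If $[1,l]$ contains no $F$-time then $P_l>0$. By \eqref{eq.aibi}, $S_{Nl}b(p)>-2\sigma l>-c_0Nl$.

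Otherwise, Lemma~\ref{l.cut} shows that $[l,n-1]$ contains no $E$-time. The maximum of $Q$ on $[l,n]$ is then attained at $n$, so $Q_n\ge Q_l\ge-LNl$. Hence
$$
S_{Nn}a(p)\ge-LNl-2\sigma n\ge-\tfrac34c_0Nn.
$$
By \eqref{eq.tail}, the union of the primitive cylinders has volume at most $2C_0e^{-c_1Nn}$. The multiplicity bound completes the proof.
\end{proof}

Call $\omega$ \emph{realized} if $C^1_\omega\ne\emptyset$. Then all the maps $G_{i_ki_{k+1}}$ are defined. For $z_0\in\RR^d$, let $z_k=(x_k,y_k)$ be its successive images under these maps. Observe that $z_0\in C^r_\omega$ if and only if $z_k\in\BB_r$ for all $k$.

Let $\gamma$ be admissible, with successive images $\gamma_k$. For $\xi\in\RR^u$ there is a unique orbit $z_k(\xi,\gamma)$ with $z_0\in\gamma$ and $x_n=\xi$. We put $h(\xi)=x_0$. By (G2),
\begin{equation}\label{eq.jac}
|\det Dh|=J_\omega^{-1}\prod_{k<n}\jmath_k(z_k,D\gamma_k(x_k))\in[2^{-n}J_\omega^{-1},2^nJ_\omega^{-1}].
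\end{equation}
If $n$ is an $F$-time, (G2) also gives
\begin{equation}\label{eq.back}
|z_k(\xi,\gamma)-z_k(\xi',\gamma)|\le\tau^{n-k}|\xi-\xi'|.
\end{equation}
If $0$ is an $E$-time and $\gamma'$ is another admissible graph, then
\begin{equation}\label{eq.forw}
|z_k(\xi,\gamma)-z_k(\xi,\gamma')|\le2\tau^k|\gamma(h(\xi))-\gamma'(h(\xi))|.
\end{equation}
Indeed, the two orbits have the same $x_n$. By backward induction, (G1) applies to every step. It yields $|z_k-z_k'|\le\tau^k|z_0-z_0'|$ and $|x_0-x_0'|\le\frac12|y_0-y_0'|$. Finally, $|y_0-y_0'|\le|\gamma(x_0)-\gamma'(x_0)|+|x_0-x_0'|$.

\begin{lemma}\label{l.volume}
Let $\omega$ be realized, of length $n$, and let $\gamma$ be admissible.
\begin{enumerate}
\item $m_\gamma(C^1_\omega)\le K^{n+1}J_\omega^{-1}$.
\item If $n$ is an $F$-time and $\gamma$ meets $C^1_\omega$, then $J_\omega^{-1}\le K^{n+1}m_\gamma(C^2_\omega)$.
\item If $0$ is an $E$-time, then $m_\gamma(C^2_\omega)\le K^{n+1}m(C^3_\omega)$.
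\end{enumerate}
In particular, $J_\omega^{-1}\le K^{n+1}m(C^3_\omega)$ if $\omega$ is hyperbolic.
\end{lemma}

\begin{proof}
Part (1) follows from \eqref{eq.jac}. For (2), let $z_0(\xi^*,\gamma)\in C^1_\omega$. By \eqref{eq.back}, $z_0(\xi,\gamma)\in C^2_\omega$ whenever $|\xi-\xi^*|\le1$, and we apply \eqref{eq.jac}.

For (3), let $|y|\le1/2$. By \eqref{eq.forw}, $z_0(\xi,\gamma)\in C^2_\omega$ implies $z_0(\xi,\gamma+y)\in C^3_\omega$. So \eqref{eq.jac} gives $m_\gamma(C^2_\omega)\le4^nm_{\gamma+y}(C^3_\omega)$. Now integrate in $y$.

For the last claim, apply (2) and (3) to a constant graph through a point of $C^1_\omega$.
\end{proof}

\section{A renewal equation}\label{s.renewal}

The goal of this section is the following expansion of correlations. Here and in Section~\ref{s.A}, $\psi$ always vanishes on $\partial M$.

\begin{proposition}\label{p.expansion}
For suitable $N$, there are $\theta<1$ and a finite subset $Z\ni1$ of the unit circle such that
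\begin{align}
\int\psi\,(\varphi\circ g^n)\,d\Leb&=\sum_{\zeta\in Z}c_\zeta\zeta^n+O(\theta^n),\label{eq.one}\\
\int\psi\,(\varphi'\circ g^l)(\varphi\circ g^{l+n})\,d\Leb&=\sum_{\xi,\zeta\in Z}c_{\xi,\zeta}\,\xi^l\zeta^n+O(\theta^l+\theta^n),\label{eq.two}
\end{align}
uniformly over $l,n\ge0$ and $\psi,\varphi,\varphi'$ in the unit ball of $C^\alpha(M)$. The coefficients are uniformly bounded, and each $c_\zeta=c_\zeta(\psi,\varphi)$ is a bilinear form of finite rank.
\end{proposition}

\subsection{A Banach space}

Let $\cE$ be the space of families $\Phi=(\Phi_i)_{i\in I}$ of complex $C^\alpha$ functions on $M$, with $\Phi_i$ supported in $\kappa_i(\BB_1)$. We read $\Phi_i$ and $\chi_i$ in the chart $\kappa_i$ and extend them by zero to $\RR^d$. Let $D=\{|x|\le2\}\subset\RR^u$. For admissible $\gamma$ and $\rho\in C^\alpha(D)$, set
$$
\Phi(i,\gamma,\rho)=\int_D\rho(x)\,\Phi_i(x,\gamma(x))\,dx .
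$$
Let $\beta=\alpha c_1/(2c_1+2L)$. This does not depend on $N$, and $\beta\le\alpha/8$. Define
\begin{gather*}
|\Phi|=\sup|\Phi(i,\gamma,\rho)|,\qquad
\|\Phi\|'=\sup\frac{|\Phi(i,\gamma,\rho)|}{\|\rho\|_0^{1/2}},\\
\|\Phi\|''=\sup\frac{|\Phi(i,\gamma,\rho)-\Phi(i,\gamma',\rho)|}{(\sup_D|\gamma-\gamma'|)^\beta},\qquad
\|\Phi\|=\max(\|\Phi\|',\|\Phi\|'').
\end{gather*}
The suprema are over all $i$, all admissible graphs and all $\|\rho\|_\alpha\le1$ for which the denominators are nonzero. We have $|\Phi|\le\|\Phi\|<\infty$ and, for any $\rho$,
\begin{equation}\label{eq.interp}
|\Phi(i,\gamma,\rho)|\le\|\Phi\|\,\|\rho\|_0^{1/2}\|\rho\|_\alpha^{1/2}.
\end{equation}

Let $\cX$ be the closure of $\cE$ in the Banach space of functions of $(i,\gamma,\rho)$, linear in $\rho$, with finite norm $\|\cdot\|$. Its elements vanish unless $\gamma$ meets $\BB_1$. The triples $(i,\gamma|_D,\rho)$ with $\gamma$ meeting $\BB_1$ and $\|\rho\|_\alpha\le1$ form a totally bounded set in the uniform metric. On this set the unit ball of $\cX$ is bounded and uniformly equicontinuous. By the Arzel\`a--Ascoli theorem, \emph{the unit ball of $\cX$ is totally bounded for $|\cdot|$}.

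\subsection{The operators}

For a word $\omega$ of length $n$, define $T_\omega:\cE\to\cE$ by
$$
(T_\omega\Phi)_{i_0}=(\Phi_{i_n}\circ g^n)\prod_{k<n}\chi_{i_k}\circ g^k,
$$
the other components being zero. Then $T_\omega=0$ unless $\omega$ is realized. Also, $T_\omega T_{\omega'}$ is the operator of the concatenation when that is defined, and is zero otherwise.

\begin{lemma}\label{l.LY}
If $\omega$ is realized and hyperbolic, of length $n\ge1$, then
$$
\|T_\omega\Phi\|\le K^nJ_\omega^{-1}\|\Phi\|\qquad\text{and}\qquad
\|T_\omega\Phi\|\le K^nJ_\omega^{-1}\big(\tau^{\beta n}\|\Phi\|+\tau^{-n}|\Phi|\big).
$$
\end{lemma}

\begin{proof}
Write $W=K^nJ_\omega^{-1}$, where $K$ may increase along the proof, and let $\|\rho\|_\alpha\le1$. If $\gamma$ misses $C^1_\omega$ then $T_\omega\Phi(i_0,\gamma,\rho)=0$. Suppose that it meets $C^1_\omega$. By \eqref{eq.back}, $|h|\le1+3\tau\le3/2$ on $D$. The change of variables $x=h(\xi)$ gives
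\begin{equation}\label{eq.change}
\begin{gathered}
T_\omega\Phi(i_0,\gamma,\rho)=\Phi(i_n,\gamma_n,\hat\rho),\\
\hat\rho=J_\omega^{-1}(\rho\circ h)\prod_{k<n}\chi_{i_k}(z_k)\,\jmath_k(z_k,D\gamma_k(x_k)).
\end{gathered}
\end{equation}
By \eqref{eq.slope} and \eqref{eq.back}, each factor of the product has $C^\alpha$ norm at most $K$ as a function of $\xi$. Therefore, with $s=\|\rho\|_0$,
\begin{equation}\label{eq.rho}
\|\hat\rho\|_0\le Ws,\qquad\|\hat\rho\|_\alpha\le W(s+\tau^{\alpha n}).
\end{equation}
So far we have used only that $n$ is an $F$-time. It follows that $|T_\omega\Phi|\le W|\Phi|$ and, by \eqref{eq.interp}, that
$$
s^{-1/2}|T_\omega\Phi(i_0,\gamma,\rho)|\le W\min\big\{(s+\tau^{\alpha n})^{1/2}\|\Phi\|,\ s^{-1/2}|\Phi|\big\}.
$$
The first term gives the first inequality for $\|T_\omega\Phi\|'$. For the second inequality, use the first term when $s\le\tau^{\alpha n}$ and the second term otherwise.

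Now let $\gamma'$ be admissible and $t=\sup_D|\gamma-\gamma'|$. Put
$$
\Delta=|T_\omega\Phi(i_0,\gamma,\rho)-T_\omega\Phi(i_0,\gamma',\rho)|.
$$
We always have $\Delta\le W|\Phi|$, which suffices when $t>1/4$. Let $t\le1/4$. By symmetry we may assume that $\gamma$ meets $C^1_\omega$, since $\Delta=0$ if neither graph does. Primes will denote the objects associated with $\gamma'$.

By \eqref{eq.forw}, $|z_k-z_k'|\le2\tau^kt$ for $\xi\in D$. Thus $h'(D)\subset D$, so that \eqref{eq.change} and \eqref{eq.rho} hold for $\gamma'$ too. Also $\sup_D|\gamma_n-\gamma_n'|\le2\tau^nt$. Since $[D\gamma-D\gamma']_\alpha\le2$, difference quotients at distance $t^{1/2}$ show that $\|D\gamma-D\gamma'\|\le Kt^{\alpha/2}$ on $D$. By \eqref{eq.slope} and induction,
$$
\|D\gamma_k(x_k)-D\gamma_k'(x_k')\|\le Kt^{\alpha/2}\qquad(0\le k\le n).
$$
Comparing the factors in \eqref{eq.change} one at a time, we get $\|\hat\rho-\hat\rho'\|_0\le Wt^{\alpha/2}$. Moreover, $\|\hat\rho-\hat\rho'\|_\alpha\le W$. Hence
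\begin{align*}
\Delta&\le|\Phi(i_n,\gamma_n,\hat\rho)-\Phi(i_n,\gamma_n',\hat\rho)|+|\Phi(i_n,\gamma_n',\hat\rho-\hat\rho')|\\
&\le W\|\Phi\|\big((\tau^nt)^\beta+t^{\alpha/4}\big)\le W\|\Phi\|\,(\tau^{\beta n}+t^\beta)\,t^\beta .
\end{align*}
This gives the first inequality for $\|T_\omega\Phi\|''$, and the second one when $t\le\tau^n$. When $t>\tau^n$, use $\Delta\le W|\Phi|$.
\end{proof}

For $\varphi\in C^\alpha(M)$, let $\chi\varphi=(\chi_i\varphi)_i\in\cE$. Fix $\psi$. Summing over words of length $n$, define
\begin{gather*}
A_n\Phi=\sum_{\omega\text{ initial}}\int\psi\,(T_\omega\Phi)_{i_0}\,d\Leb,\qquad
R_n=\sum_{\omega\text{ simple}}T_\omega,\\
B_n\varphi=\sum_{\omega\text{ final}}T_\omega(\chi\varphi),\qquad
H_n=\sum_{\omega\text{ hyperbolic}}T_\omega .
\end{gather*}
Note that $H_0$ is the identity and $R_0=0$. We also need \emph{marked} versions $A_n^l$, $R_n^l$, $B_n^l$, in which every term is multiplied by $\varphi'\circ g^l$. Here $0\le l<n$ for the first two, and $0\le l\le n$ for the last one.

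\begin{lemma}\label{l.sums}
If $N$ is large, then
\begin{gather*}
|A_n\Phi|\le C3^{-n}\|\psi\|_\alpha\|\Phi\|,\qquad\|R_n\Phi\|\le C3^{-n}\|\Phi\|,\\
\|B_n\varphi\|\le C3^{-n}\|\varphi\|_\alpha .
\end{gather*}
The marked versions satisfy the same bounds multiplied by $\|\varphi'\|_\alpha$. Moreover, there are constants $C_n$ with $\|R_n\Phi\|\le10^{-n}\|\Phi\|+C_n|\Phi|$.
\end{lemma}

\begin{proof}
We have $\|R_n\Phi\|\le\max_i\sum_{i_0=i}\|T_\omega\Phi\|$, where the sum is over realized simple words. Lemmas~\ref{l.tail}, \ref{l.volume} and~\ref{l.LY} give
$$
\|R_n\Phi\|\le CK^ne^{-c_1Nn}\|\Phi\|,\qquad\|R_n\Phi\|\le(K\tau^\beta)^n\|\Phi\|+C_n|\Phi|.
$$

Let $\omega$ be initial, so that $n$ is an $F$-time. Slice the integral defining $A_n$ along the constant graphs $\gamma\equiv y$. On each slice, the density $\rho$ is $\psi$ times the Jacobian of the chart, so $\|\rho\|_\alpha\le C\|\psi\|_\alpha$. A slice contributes only if it meets $C^1_\omega$. In that case \eqref{eq.change}, \eqref{eq.rho} and Lemma~\ref{l.volume}(2) bound its contribution by $CK^n\|\psi\|_\alpha|\Phi|\,m_\gamma(C^2_\omega)$. Integrating in $y$ and using Lemma~\ref{l.tail},
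$$
|A_n\Phi|\le CK^ne^{-c_1Nn}\|\psi\|_\alpha|\Phi|.
$$

For a final word, $0$ is an $E$-time. So Lemma~\ref{l.volume}(3) and Lemma~\ref{l.tail} give
$$
|B_n\varphi(i,\gamma,\rho)|\le CK^ne^{-c_1Nn}\|\varphi\|_0\|\rho\|_0 .
$$
Each term of $(B_n\varphi)_i$ has $C^\alpha$ norm at most $C(n+1)e^{LNn}\|\varphi\|_\alpha$, and at most $K^{n+1}$ terms are nonzero at any point. Thus, if $\|\rho\|_\alpha\le1$ and $t=\sup_D|\gamma-\gamma'|$,
\begin{align*}
|B_n\varphi(i,\gamma,\rho)-B_n\varphi(i,\gamma',\rho)|&\le CK^n\|\varphi\|_\alpha\min\{e^{-c_1Nn},e^{LNn}t^\alpha\}\\
&\le CK^ne^{-c_1Nn/2}\|\varphi\|_\alpha\,t^\beta .
\end{align*}
In the last step the minimum is bounded by the geometric mean with weights $1-\beta/\alpha$ and $\beta/\alpha$.

Since $K$, $c_1$ and $\beta$ do not depend on $N$, we can choose $N$ with $Ke^{-c_1N/2}\le1/3$ and $K\tau^\beta\le1/10$. Finally, marking replaces the single factor $\chi_{i_l}$ by $\chi_{i_l}\varphi'$. This is a $C^\alpha$ function with support in $\BB_1$ and norm at most $C\|\varphi'\|_\alpha$, and the estimates above apply to it in the same way.
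\end{proof}

We fix such an $N$ and extend the operators to $\cX$. The series $A(z)=\sum z^nA_n$, $R(z)=\sum z^nR_n$ and $B(z)=\sum z^nB_n$ converge for $|z|<3$. By Lemma~\ref{l.cut}, for small $z$,
$$
H(z):=\sum_{n\ge0}z^nH_n=(1-R(z))^{-1}.
$$

\begin{lemma}\label{l.mero}
$H(z)$ extends meromorphically to $|z|<2$, with principal parts of finite rank. It has no poles in $|z|<1$, and its poles on $|z|=1$ are simple.
\end{lemma}

\begin{proof}
Let $|z|<2$. Apply the last bound of Lemma~\ref{l.sums} to finitely many terms of $R(z)$, and the bound $C3^{-n}$ to the others. This gives $\|R(z)\Phi\|\le\frac12\|\Phi\|+C|\Phi|$, and so
$$
\|\Phi\|\le2\|(1-R(z))\Phi\|+2C|\Phi| .
$$
The unit ball of $\cX$ is totally bounded for $|\cdot|$. It follows that $1-R(z)$ has finite-dimensional kernel and closed range. The index of such operators is locally constant~\cite[Chapter~IV, \S5]{Kato}, and it vanishes at $z=0$. So $1-R(z)$ is a holomorphic family of Fredholm operators on a disk, invertible at one point. By the analytic Fredholm theorem~\cite{GS}, its inverse is meromorphic with principal parts of finite rank.

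Let $\Phi\in\cE$. Since $\sum_i\chi_i\le1$, we have $\|(H_n\Phi)_i\|_0\le K\max_j\|\Phi_j\|_0$ for all $n$. Hence each scalar function $z\mapsto(H(z)\Phi)(i,\gamma,\rho)$ is holomorphic in $|z|<1$ and is $O((1-|z|)^{-1})$ there. Consider the Laurent coefficients of negative order at a pole in $|z|<1$, and those of order $\le-2$ at a pole on $|z|=1$. We have shown that they annihilate $\cE$. Since $\cE$ is dense, they are zero.
\end{proof}

\subsection{Proof of Proposition~\ref{p.expansion}}

Choose $n_0$ such that $\sum_i\chi_i=1$ on $g^{n_0}(M)$. Replacing $\psi\Leb$ by its image under $g^{n_0}$ multiplies $\|\psi\|_\alpha$ by at most $C$. It shifts $n$ in \eqref{eq.one}, and $l$ in \eqref{eq.two}, by $n_0$, and the omitted values are absorbed by the error terms. So we may assume that $\psi$ is supported in $g^{n_0}(M)$.

Let $Z$ consist of $1$ and the inverses of the poles of $H$ on the unit circle. Let $q(z)=\prod_{\zeta\in Z}(1-\zeta z)$. Choose $\theta\in(1/2,1)$ such that $qH$ is holomorphic near $\{|z|\le1/\theta\}$.

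Denote the left hand side of \eqref{eq.two} by $u_{l,n}$. Insert $\sum_i\chi_i\circ g^k=1$ for each $0\le k\le l+n$, and factor the resulting words by Lemma~\ref{l.cut}. The factor $\chi_{i_l}\circ g^l$ belongs either to the initial word, or to one simple word, or to the final word. Accordingly, for small $z$ and $w$,
\begin{equation}\label{eq.renewal}
\sum_{l,n\ge0}u_{l,n}z^lw^n=\big(A^*+A(z)H(z)R^*\big)H(w)B(w)\varphi+A(z)H(z)B^*\varphi,
\end{equation}
where
$$
A^*=\sum_{l\ge0,\,n\ge1}z^lw^nA_{l+n}^l,\quad R^*=\sum_{l\ge0,\,n\ge1}z^lw^nR^l_{l+n},\quad B^*=\sum_{l,n\ge0}z^lw^nB^l_{l+n}.
$$
These three series converge for $|z|,|w|<3$ by Lemma~\ref{l.sums}. So the product of \eqref{eq.renewal} with $q(z)q(w)$ is holomorphic and uniformly bounded for $|z|,|w|\le1/\theta$. Its Taylor coefficients $e_{j,k}$ are therefore $O(\theta^{j+k})$. Writing $1/q(z)=\sum_\zeta r_\zeta/(1-\zeta z)$, we find
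$$
u_{l,n}=\sum_{\xi,\zeta\in Z}r_\xi r_\zeta\,\xi^l\zeta^n\sum_{j\le l,\ k\le n}e_{j,k}\,\xi^{-j}\zeta^{-k}.
$$
Extending the inner sum to all $j,k\ge0$ changes it by $O(\theta^l+\theta^n)$. This proves \eqref{eq.two}.

In the same way, the generating function of the left hand side of \eqref{eq.one} is $A(z)H(z)B(z)\varphi$. This gives \eqref{eq.one} with $c_\zeta=A(1/\zeta)\Pi_\zeta B(1/\zeta)\varphi$, where $\Pi_\zeta=\lim_{z\to1/\zeta}(1-\zeta z)H(z)$. By Lemma~\ref{l.mero}, $\Pi_\zeta$ has finite rank. \qed

\section{Proof of Theorem~\ref{main.mixing}}\label{s.A}

Proposition~\ref{p.expansion} remains valid for every power of $g$, with $Z$ replaced by the corresponding set of powers. So we may replace $g$ by a power, still written $g=f^k$, and assume that $1$ is the only root of unity in $Z$.

\begin{lemma}\label{l.ae}
For almost every $x\in M$, the measures $n^{-1}\sum_{j<n}\delta_{g^j(x)}$ converge to an ergodic measure $\nu_x$ of $g$.
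\end{lemma}

\begin{proof}
Take $\psi>0$ on $\operatorname{int}(M)$ and a real $\varphi\in C^\alpha(M)$. Put $Y_n=n^{-1}\sum_{j<n}\varphi\circ g^j$, and sum \eqref{eq.two} with $\varphi'=\varphi$. For $n'\ge n$, the errors and the terms with $(\xi,\zeta)\ne(1,1)$ contribute $O(n')$ to $nn'\int\psi Y_nY_{n'}\,d\Leb$. Hence
$$
\int\psi\,Y_nY_{n'}\,d\Leb=c_{1,1}+O(1/n),\qquad\int\psi\,(Y_n-Y_{n'})^2\,d\Leb=O(1/n).
$$
So $Y_n$ has a limit $Y$ in $L^2(\psi\Leb)$, and $\sum_j\|Y_{j^2}-Y\|_2^2<\infty$. Thus $Y_{j^2}\to Y$ almost everywhere. As $\varphi$ is bounded, $Y_n\to Y$ almost everywhere. Using a countable uniformly dense set of functions $\varphi$, we obtain the invariant measures $\nu_x$. We also obtain $\int\psi(x)\,\nu_x(\varphi)^2\,d\Leb=c_{1,1}$.

For arbitrary $\psi,\varphi,\varphi'$, averaging \eqref{eq.two} over $l$ now gives
\begin{equation}\label{eq.avg}
\int\psi(x)\,\nu_x\big(\varphi'\cdot\varphi\circ g^n\big)\,d\Leb(x)=\sum_{\zeta\in Z}c_{1,\zeta}\,\zeta^n+O(\theta^n).
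\end{equation}
Return to $\psi>0$ and real $\varphi'=\varphi$, and average over $n$. Let $\bar\varphi_x$ be the projection of $\varphi$ onto the invariant functions in $L^2(\nu_x)$. The mean ergodic theorem gives
$$
\int\psi(x)\,\nu_x(\bar\varphi_x^2)\,d\Leb=c_{1,1}=\int\psi(x)\,\nu_x(\varphi)^2\,d\Leb.
$$
So $\bar\varphi_x$ has zero variance for almost every $x$. Letting $\varphi$ run over the countable dense set, we conclude that almost every $\nu_x$ is ergodic.
\end{proof}

\begin{lemma}\label{l.finite}
Outside a set of zero volume, $\nu_x$ takes finitely many values $\nu_1,\dots,\nu_r$.
\end{lemma}

\begin{proof}
Averaging \eqref{eq.one} gives $c_1(\psi,\varphi)=\int\psi(x)\nu_x(\varphi)\,d\Leb$. This form has finite rank. So the measures $\int\psi(x)\nu_x\,d\Leb$ lie in a fixed finite-dimensional space. By density, the same holds for all $\psi\in L^1$.

If the lemma failed, there would be infinitely many disjoint Borel sets $\mathcal Y_j$ of ergodic measures with $\Leb\{x:\nu_x\in\mathcal Y_j\}>0$. The measures $\int_{\{\nu_x\in\mathcal Y_j\}}\nu_x\,d\Leb$ would be nonzero and mutually singular, hence linearly independent. This is a contradiction.
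\end{proof}

We discard the values taken on null sets. Then $\nu_1,\dots,\nu_r$ are exactly the physical measures of $g$, and their basins cover a set of full volume.

\begin{lemma}
The estimates \eqref{eq.mixing} and \eqref{eq.conv} hold.
\end{lemma}

\begin{proof}
The indicator functions of the basins are linearly independent in $L^\infty$. So, given $j$, there is $\psi\in C^\alpha$ whose integral is $1$ on $\cB(\nu_j)$ and $0$ on the other basins. For this $\psi$, \eqref{eq.avg} reads
$$
\int\varphi'\,(\varphi\circ g^n)\,d\nu_j=\sum_{\zeta\in Z}c_{1,\zeta}\,\zeta^n+O(\theta^n).
$$
For $|\zeta|=1$, let $\pi_\zeta$ be the orthogonal projection of $L^2(\nu_j)$ onto $\{v:v\circ g=\zeta v\}$. By the mean ergodic theorem, $\int\varphi'\,\pi_\zeta\varphi\,d\nu_j$ equals $c_{1,\zeta}$ if $\zeta\in Z$, and vanishes otherwise. Thus the eigenvalues of $(g,\nu_j)$ lie in $Z$. They form a group, which is finite and hence consists of roots of unity. So $1$ is the only eigenvalue. It follows that $c_{1,\zeta}=0$ for $\zeta\ne1$ and $c_{1,1}=\nu_j(\varphi')\nu_j(\varphi)$. This is \eqref{eq.mixing}.

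Now let $\psi$ be arbitrary. By \eqref{eq.one},
$$
c_\zeta(\psi,\varphi)=\lim_n\frac1n\sum_{l<n}\zeta^{-l}\int\psi\,(\varphi\circ g^l)\,d\Leb .
$$
Therefore $|c_\zeta(\psi,\varphi)|\le\int|\psi(x)|\,\nu_x(|\varphi|)\,d\Leb$ and $c_\zeta(\psi,\varphi\circ g)=\zeta c_\zeta(\psi,\varphi)$. So $c_\zeta(\psi,\cdot)$ is a measure with a bounded density $v$ with respect to $\sum_j\nu_j$, and $v\circ g^{-1}=\zeta v$. By the previous paragraph, $v=0$ unless $\zeta=1$. Now \eqref{eq.one} and the formula for $c_1$ give \eqref{eq.conv}.
\end{proof}

The measure $\mu_j=k^{-1}\sum_{i<k}f^i_*\nu_j$ is ergodic for $f$, and its basin contains $\cB(\nu_j)$. Thus the $\mu_j$ are all the physical measures of $f$, and their basins have full volume. By \eqref{eq.tail} and the Borel--Cantelli lemma, $\int a\,d\mu_j\le-c_0$ and $\int b\,d\mu_j\le-c_0$. The signs of the exponents then follow from \eqref{eq.ab}. This completes the proof of Theorem~\ref{main.mixing}.

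\section{Proof of Theorem~\ref{main.classes}}\label{s.B}

We use an observation from~\cite[Section~3]{GLVY}. Since $f^n$ is injective, $\int|\det Df^n|\,d\Leb\le\Leb(M)$. So, for every $\varepsilon>0$,
\begin{equation}\label{eq.markov}
\Leb\{|\det Df^n|>e^{\varepsilon n}\}\le\Leb(M)\,e^{-\varepsilon n}.
\end{equation}

\emph{Case (1).} For a hyperplane $H\subset T_xM$, the number $|\det Df^n(x)|$ is the product of $|\det Df^n|_H|$ and the norm of the map induced on the line $T_xM/H$. By duality, the maximum of this norm over $H\supset E^u_x$ is the norm of the map induced on $T_xM/E^u_x$. The angle between $E^u$ and $E^{cs}$ is bounded below, and so, up to uniform factors,
\begin{equation}\label{eq.pve}
\|Df^n|_{E^{cs}_x}\|\asymp\frac{|\det Df^n(x)|}{\min_{H\supset E^u_x}|\det Df^n|_H|}.
\end{equation}
By compactness, there is $c>0$ such that $|\det Df|_H|\ge e^c$ for all $H\supset E^u$ and $\|(Df|_{E^u})^{-1}\|\le e^{-c}$. Then \eqref{eq.ab} holds with
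$$
a=\log|\det Df|-c,\qquad b=-c.
$$
For any $c_0\le c/3$, \eqref{eq.tail} follows from \eqref{eq.markov}.

\emph{Case (2).} The Gibbs $u$-states form a compact convex set~\cite[Section~11.2]{BDV}. We use the large deviations theorem of Crovisier, Yang, Zhang~\cite{CYZ}: for continuous $\phi$ and $\varepsilon>0$, the volume of
$$
\Big\{n^{-1}S_n\phi>\varepsilon+\max\Big\{\int\phi\,d\mu:\mu\text{ is a Gibbs $u$-state}\Big\}\Big\}
$$
decays exponentially in $n$.

Let $\mathcal G$ be the compact set of Gibbs $u$-states with $\int\log|\det Df|\,d\mu\le0$. Consider $a=l^{-1}\log\|Df^l|_E\|$ with $l=2^j$. As $j\to\infty$, the continuous functions $\mu\mapsto\int a\,d\mu$ decrease to $\int\lambda_E^{\max}\,d\mu$. By compactness we may fix $l$ with $\int a\,d\mu<0$ on $\mathcal G$. Split an orbit segment into blocks of length $l$, and average over the $l$ possible starting positions. This shows that $\log\|Df^n|_E\|-S_na$ is bounded above, as required in \eqref{eq.ab}.

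The pairs $(\int\log|\det Df|\,d\mu,\int a\,d\mu)$, with $\mu$ a Gibbs $u$-state, form a compact convex subset of the plane. It is disjoint from the quadrant $\{X\le0,\,Y\ge0\}$. Hence some functional $qY-pX$ with $p,q\ge0$ is negative on it. By compactness we may increase $q$ slightly, and then normalize it to be $1$. So there is $\varepsilon>0$ with
$$
\int(a-p\log|\det Df|)\,d\mu\le-3\varepsilon\quad\text{for all Gibbs $u$-states }\mu.
$$
By the large deviations theorem and \eqref{eq.markov}, outside a set of exponentially small volume we have $S_na\le p\log|\det Df^n|-2\varepsilon n\le-\varepsilon n$. The same argument applies to $b=l^{-1}\log\|(Df^l|_F)^{-1}\|$ for a suitable $l$. \qed

\section{Proof of Theorem~\ref{main.stability}}

We keep the functions $a=\log|\det Df|-c$ and $b=-c$ of Section~\ref{s.B}, with $c_0\le c/3$. For $\tilde f$ close to $f$ in the $C^1$ topology, and for given $N$ and $\Gamma$, put $\tilde g=\tilde f^N$ and
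\begin{gather*}
\Omega_0(\tilde f)=\Big\{x:\sum_{k<n}\log\|D\tilde g|_{E^{cs}(\tilde g^kx)}\|\le\Gamma-n\text{ for all }n\ge1\Big\},\\
\Omega(\tilde f)=\bigcup_{j<N}\tilde f^j(\Omega_0(\tilde f)).
\end{gather*}
Here $E^{cs}$ is the bundle of $\tilde f$. These sets are closed.

\begin{lemma}\label{l.tight}
Given $\varepsilon>0$, there are $N$, $\Gamma$ and a $C^1$ neighborhood of $f$ such that $\mu(\Omega(\tilde f))\ge1-\varepsilon$ for every $\tilde f$ in this neighborhood and every physical measure $\mu$ of $\tilde f$.
\end{lemma}

\begin{proof}
We use the charts and the numbers $a_i,b_i,J_i$ constructed for $f$. Cylinders and Birkhoff sums now refer to $\tilde f$. Once $N$ and $\delta$ are fixed, the following hold for all $\tilde f$ close enough to $f$.
\begin{itemize}
\item The inequalities \eqref{eq.aibi} hold, and $\log\|D\tilde g|_{E^{cs}}\|\le a_i+1$ on $\kappa_i(\BB_1)$.
\item The bound \eqref{eq.tail} holds with constants independent of $\tilde f$. This follows from \eqref{eq.markov} for $\tilde f$, because $\log|\det D\tilde f|$ is within $c/3$ of $\log|\det Df|$.
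\item The derivatives of the maps $G_{ij}$ are $C^0$ close to $\operatorname{diag}(U,V)$.
\end{itemize}
Lemmas~\ref{l.tail} and~\ref{l.volume} use nothing else, provided that we work with all $C^1$ graphs of slope at most $1$. So they hold with uniform constants. Since $b_i\le-\sigma$, every time is an $F$-time.

Consider the sum of $J_\omega^{-1}$ over the realized simple words of length $n$ with a given first letter. By the two lemmas it is at most $K^n$. It is at most $K^ne^{-c_1Nn/2}$ if $n\ge r$, for some $r$ independent of $\tilde f$.

Call a hyperbolic word of length $T$ \emph{slow} if its simple factors of length $\ge r$ have total length at least $\varepsilon T$. There are at most $2^T$ choices for the sequence of lengths of the factors, and $J_\omega$ is multiplicative under concatenation. With Lemma~\ref{l.volume}(1), this gives
$$
\sum_{\omega\text{ slow of length }T}\Leb(C^1_\omega)\le C\big(Ke^{-c_1N\varepsilon/2}\big)^T .
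$$
Choose $N$ so large that this is summable in $T$ and $\sigma\ge2$.

By the Borel--Cantelli lemma there is $x\in\cB(\mu)$ with two properties. Each $\tilde g^t(x)$ lies in only finitely many slow cylinders, and $S_na(x)\le-c_0n$ for large $n$. Choose letters $i_k$ with $\tilde g^k(x)\in\kappa_{i_k}(\BB_1)$. By \eqref{eq.aibi}, $Q_n\to-\infty$. So infinitely many times $t$ satisfy $Q_l\le Q_t$ for all $l\ge t$. List them as $t_0<t_1<\cdots$.

The word $(i_{t_0},\dots,i_{t_j})$ is hyperbolic, with cut times $t_0,\dots,t_j$. For large $j$ it is not slow. Hence at least $(1-\varepsilon)(t_j-t_0)$ of the integers $k<t_j$ satisfy $k<t_l<k+r$ for some $l$. For such $k$ we have $Q_{k+n}-Q_k\le\Gamma:=r(LN+\sigma)$ for all $n$, and so $\tilde g^k(x)\in\Omega_0(\tilde f)$. Thus the $\tilde f$-orbit of $x$ visits the closed set $\Omega(\tilde f)$ with upper frequency at least $1-\varepsilon$. As $x\in\cB(\mu)$, the lemma follows.
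\end{proof}

We recall some facts from~\cite[Section~11.2]{BDV}, for $C^{1+}$ partially hyperbolic diffeomorphisms. Physical measures are Gibbs $u$-states. Almost all ergodic components of a Gibbs $u$-state are Gibbs $u$-states, and those with negative center exponents are physical. Almost every unstable leaf of an ergodic Gibbs $u$-state has almost all its points in the basin. In addition, by Yang~\cite[Theorem~B]{Y1}, a limit of Gibbs $u$-states of the maps $f_n$ is a Gibbs $u$-state of $f$.

\emph{Proof of (1).} The measure $\mu$ is a Gibbs $u$-state. Fix $\varepsilon>0$, and take $N$ and $\Gamma$ from Lemma~\ref{l.tight}. The bundle $E^{cs}$ depends continuously on the map, so every accumulation point of the sets $\Omega(f_n)$ lies in $\Omega(f)$. Therefore $\mu(\Omega(f))\ge1-\varepsilon$. Center exponents are negative on $\Omega(f)$, and $\varepsilon$ is arbitrary. So almost every ergodic component of $\mu$ is a physical measure of $f$.

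\emph{Proof of (2).} We use the Hopf argument, as in~\cite{BV}. Suppose that the measure $\min(\mu,\mu')$ has mass greater than $2\varepsilon>0$, and apply Lemma~\ref{l.tight}. Along a subsequence, the restrictions of $\mu_n$ and $\mu_n'$ to $\Omega(f_n)$ converge to measures $\bar\mu\le\mu$ and $\bar\mu'\le\mu'$ of mass at least $1-\varepsilon$. Then $\min(\bar\mu,\bar\mu')\ne0$, so the two supports have a common point $p$.

By the plaque family theorem~\cite[Theorem~5.5]{HPS} and the equicontinuity of the derivatives $Df_n$, the points of $\Omega(f_n)$ have local stable manifolds of dimension $\dim E^{cs}$, tangent to $E^{cs}$, whose size is bounded below independently of $n$. Let $V$ be a neighborhood of $p$ much smaller than this size.

For large $n$, both $\mu_n(V\cap\Omega(f_n))$ and $\mu_n'(V)$ are positive. The measures $\mu_n$ and $\mu_n'$ are ergodic Gibbs $u$-states, by Theorems~\ref{main.mixing} and~\ref{main.classes}. So some unstable disk contains a set $X\subset V\cap\Omega(f_n)\cap\cB(\mu_n)$ of regular points with positive leaf volume. Another unstable disk, of uniform radius and centered in $V$, has almost all its points in $\cB(\mu_n')$. The stable manifolds of the points of $X$ cross the second disk. By absolute continuity of the stable lamination~\cite{PS}, they meet it in a set of positive leaf volume. So $\cB(\mu_n)$ meets $\cB(\mu_n')$, contradicting $\mu_n\ne\mu_n'$.

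For the last assertion, suppose that $f$ has $s$ physical measures and that each $f_n$ has at least $s'$. Along a subsequence, (1) and (2) provide $s'$ mutually singular convex combinations of $s$ measures. Thus $s'\le s$. If $s'=s$, these limits are exactly the physical measures of $f$. \qed

\section{A partially volume expanding map that is not mostly contracting}

We now prove Theorem~\ref{main.example}. The map will be built from a family of contractions of $\mathbb C$ whose images are spread out. They all have $\infty$ as a repelling fixed point. A reparametrization of the stable direction of the base will supply the Jacobian required by \eqref{eq.pve}.

Identify $S^2$ with $\mathbb C\cup\{\infty\}$, with the metric $|dy|/(1+|y|^2)$.

\begin{lemma}
There are $R>1$ and a smooth loop $\zeta:\RR/\mathbb Z\to\mathbb C$ such that the maps $Z_t(y)=R(y+\zeta(t))$ satisfy
$$
w(y):=\int_0^1\|DZ_t(y)\|\,dt<\frac13\quad\text{for all }y\in S^2.
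$$
\end{lemma}

\begin{proof}
The derivative of $y\mapsto R(y+\zeta)$ has norm $R(1+|y|^2)/(1+R^2|y+\zeta|^2)$. Average this over $\zeta$ uniformly distributed in the unit disk. For $|y|\ge2$, including $y=\infty$, the average is at most $5/R$. For $|y|\le2$ it is at most
$$
\frac{5R}{\pi}\int_{|v|\le3}\frac{dv}{1+R^2|v|^2}=\frac{5\log(1+9R^2)}{R}.
$$
Fix $R$ so that both bounds are less than $1/4$. The norm of the derivative is continuous in $(y,\zeta)$ on a compact set. So it suffices to take a smooth loop in the disk whose distribution is weakly$^*$ close to the uniform one.
\end{proof}

Let $A$ be a hyperbolic automorphism of $\TT^2$ with eigenvalues $\lambda>1$ and $\lambda^{-1}$. Let $e$ be the stable eigenvector whose first coordinate is $1$. Put
$$
Y_t=Z_t^{-1},\qquad q(t,y)=\frac{\|DZ_t(y)\|}{w(y)},\qquad v(t,y)=\int_0^t(q(s,y)-1)\,ds .
$$
The function $v$ is smooth and $1$-periodic in $t$. For $x=(x_1,x_2)\in\TT^2$ and $y\in S^2$, define
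$$
f(x,y)=\big(A^n(x+v(x_1,y')e),\ y'\big),\qquad y'=Y_{x_1}(y).
$$
For fixed $y'$, the map $x\mapsto x+v(x_1,y')e$ is a diffeomorphism of $\TT^2$ with Jacobian $q(x_1,y')>0$. So $f$ is a $C^\infty$ diffeomorphism. Since $Y_t$ is conformal,
\begin{equation}\label{eq.det}
|\det Df|=q(x_1,y')\,\|DY_{x_1}(y)\|^2=\frac{\|DY_{x_1}(y)\|}{w(y')}\ge3\|DY_{x_1}(y)\| .
\end{equation}

\begin{lemma}
If $n$ is large, every sufficiently high iterate of $f$ is partially hyperbolic and partially volume expanding, with $E^{cs}=\RR e\oplus TS^2$.
\end{lemma}

\begin{proof}
The bundle $E=\RR e\oplus TS^2$ is invariant, and $Df$ acts on the quotient by $E$ as multiplication by $\lambda^n$. If $Df(se,\upsilon)=(s'e,\upsilon')$, then
$$
|\upsilon'|\le\|DY_{x_1}(y)\|\,|\upsilon|+C|s|,\qquad|s'|\le C\lambda^{-n}(|s|+|\upsilon|),
$$
with $C$ independent of $n$. Give $E$ the norm $\max(W|s|,|\upsilon|)$. Taking first $W$ and then $n$ large, we get $\|Df|_E\|\le2\|DY_{x_1}(y)\|$ in this norm.

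We may also assume that $\lambda^n>2\max_{t,y}\|DY_t(y)\|$. Then the graph transform gives an invariant line bundle $E^u$ complementary to $E$. It expands at the rate $\lambda^n$ and dominates $E$. By \eqref{eq.det},
$$
\|Df^l|_E\|\le C(2/3)^l|\det Df^l|\quad\text{for all }l\ge1.
$$
By \eqref{eq.pve}, $|\det Df^l|_H|\ge C^{-1}(3/2)^l$ for every hyperplane $H\supset E^u$. This exceeds $1$ for large $l$.
\end{proof}

Fix such an iterate $f^l$. The torus $\TT^2\times\{\infty\}$ is invariant and transverse to $E$. By domination, it is tangent to $E^u$, and so it is a union of unstable leaves. Ces\`aro limits of the iterates of the volume on an unstable segment are Gibbs $u$-states~\cite[Section~11.2]{BDV}. Hence the torus supports an ergodic Gibbs $u$-state of $f^l$.

Along the torus the line $\RR e$ is invariant. The map induced by $Df$ on $E/\RR e$ is $DY_t(\infty)$, which is conformal with norm $R$. So this Gibbs $u$-state has two center exponents equal to $l\log R>0$. This proves Theorem~\ref{main.example}.

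\begin{thebibliography}{99}

\bibitem{ABV} J. F. Alves, C. Bonatti, M. Viana, \emph{SRB measures for partially hyperbolic systems whose central direction is mostly expanding}, Invent. Math. 140 (2000).

\bibitem{AL} J. F. Alves, X. Li, \emph{Gibbs--Markov--Young structures with (stretched) exponential tail for partially hyperbolic attractors}, Adv. Math. 279 (2015).

\bibitem{BLT} X. Bai, W. Lin, X. Tian, \emph{Pesin's entropy formula on attractors with continuous invariant splittings}, arXiv:2610.32820.

\bibitem{BT} V. Baladi, M. Tsujii, \emph{Anisotropic H\"older and Sobolev spaces for hyperbolic diffeomorphisms}, Ann. Inst. Fourier 57 (2007).

\bibitem{BDV} C. Bonatti, L. J. D\'iaz, M. Viana, \emph{Dynamics beyond uniform hyperbolicity}, Springer, 2005.

\bibitem{BV} C. Bonatti, M. Viana, \emph{SRB measures for partially hyperbolic systems whose central direction is mostly contracting}, Israel J. Math. 115 (2000).

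\bibitem{CM} Y. Cao, Z. Mi, \emph{Physical measures for partially hyperbolic systems with $u$-definite subbundles}, arXiv:2610.24743.

\bibitem{Cas} A. Castro, \emph{Backward inducing and exponential decay of correlations for partially hyperbolic attractors}, Israel J. Math. 130 (2002).

\bibitem{CYZ} S. Crovisier, D. Yang, J. Zhang, \emph{Empirical measures of partially hyperbolic attractors}, Comm. Math. Phys. 375 (2020).

\bibitem{DL} M. Demers, C. Liverani, \emph{Stability of statistical properties in two-dimensional piecewise hyperbolic maps}, Trans. Amer. Math. Soc. 360 (2008).

\bibitem{Dol} D. Dolgopyat, \emph{On dynamics of mostly contracting diffeomorphisms}, Comm. Math. Phys. 213 (2000).

\bibitem{DVY} D. Dolgopyat, M. Viana, J. Yang, \emph{Geometric and measure-theoretical structures of maps with mostly contracting center}, Comm. Math. Phys. 341 (2016).

\bibitem{GLVY} S. Gan, M. Li, M. Viana, J. Yang, \emph{Partially volume expanding diffeomorphisms}, Ann. Henri Poincar\'e 22 (2021); arXiv:2003.11918.

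\bibitem{GS} I. Gohberg, E. Sigal, \emph{An operator generalization of the logarithmic residue theorem and the theorem of Rouch\'e}, Math. USSR Sb. 13 (1971).

\bibitem{Gou} S. Gou\"ezel, \emph{Sharp polynomial estimates for the decay of correlations}, Israel J. Math. 139 (2004).

\bibitem{GL} S. Gou\"ezel, C. Liverani, \emph{Banach spaces adapted to Anosov systems}, Ergodic Theory Dynam. Systems 26 (2006).

\bibitem{HPS} M. Hirsch, C. Pugh, M. Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem{Kato} T. Kato, \emph{Perturbation theory for linear operators}, Springer, 1976.

\bibitem{MCY} Z. Mi, Y. Cao, D. Yang, \emph{A note on partially hyperbolic systems with mostly expanding centers}, Proc. Amer. Math. Soc. 145 (2017).

\bibitem{PS} C. Pugh, M. Shub, \emph{Ergodic attractors}, Trans. Amer. Math. Soc. 312 (1989).

\bibitem{Sar} O. Sarig, \emph{Subexponential decay of correlations}, Invent. Math. 150 (2002).

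\bibitem{SZ} A.-S. Sznitman, M. Zerner, \emph{A law of large numbers for random walks in random environment}, Ann. Probab. 27 (1999).

\bibitem{Y1} J. Yang, \emph{Entropy along expanding foliations}, Adv. Math. 389 (2021); arXiv:1601.05504.

\bibitem{Y2} J. Yang, \emph{Geometrical and measure-theoretic structures of maps with mostly expanding center}, arXiv:1904.10880.

\bibitem{YS} \emph{Young structures for partially hyperbolic systems with mostly contracting central direction}, arXiv:2503.21429.

\end{thebibliography}

\end{document}
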